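\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small]{titlesec}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Complex Instantons and Quantum Tunneling\\ in Strong Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

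\begin{document}
\maketitle

\begin{abstract}
We consider a particle in an analytic double well of depth $\lambda^2$ and a constant magnetic field of strength $\lambda|b|$, where $b$ is arbitrary and $\lambda\to\infty$. Under a condition on the potential in one direction transverse to the wells, we prove that the exponential rate of the eigenvalue splitting is the action of a complex classical trajectory. This action is also the distance between the wells in an explicit magnetic Agmon metric. When the trajectory is non-degenerate we obtain the leading asymptotics of the splitting, and we show that the formula survives every small analytic perturbation which respects the inversion symmetry. In the plane this gives, at every field strength, a tunneling formula for an open set of potentials. The main step is a stationary phase argument for the Feynman--Kac--It\^o formula, which restores positivity of the heat kernel after a partial Fourier transform.
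\end{abstract}

\section{Introduction}

Let $V\ge0$ be a potential with two non-degenerate zeros, exchanged by a symmetry, and let $P=-i\nabla$. For large $\lambda$ the two lowest eigenvalues $E_0<E_1$ of $P^2+\lambda^2V$ are exponentially close. Simon \cite{Sim84} and Helffer and Sj\"ostrand \cite{HS84} proved that
\begin{equation}\label{simon}
\lim_{\lambda\to\infty}-\frac1\lambda\log(E_1-E_0)=\inf_\gamma\int\Big(\frac14|\dot\gamma|^2+V(\gamma)\Big)ds,
\end{equation}
where $\gamma$ runs from one well to the other. The right side is the Agmon distance between the wells, and a minimizer is called an instanton.

Now add a magnetic field on the same scale:
\begin{equation}\label{H}
H^\lambda=(P-\lambda A)^2+\lambda^2V .
\end{equation}
The Feynman--Kac--It\^o formula expresses the heat kernel of $H^\lambda$ through the action
\begin{equation}\label{action}
\int\Big(\frac14\dot\gamma\cdot\dot\gamma-iA(\gamma)\cdot\dot\gamma+V(\gamma)\Big)ds .
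\end{equation}
This action is complex, its critical paths leave the real space, and the positivity behind \eqref{simon} is lost. Fefferman, Shapiro and Weinstein \cite{FSW22} obtained a lower bound on the splitting for radial, compactly supported wells by means of a Bessel function identity. They noted that no magnetic Agmon metric was known, left non-radial wells open, and asked the following \cite[Section 1.1]{FSW22}.

\medskip
\noindent{\it Question: Can the magnetic splitting be derived from the action \eqref{action} by stationary phase, in analogy with \eqref{simon}?}
\medskip

We show that it can, with no smallness condition on the field, for a class of analytic potentials which we now describe. Write points of $\RR^\nu$, $\nu=n+1\ge2$, as $(x,z)\in\RR^n\times\RR$, and take
\[
A(x,z)=(0,\,b\cdot x),\qquad b\in\RR^n .
\]
For $n=1$ this is the general constant field in the plane. For $n=2$ it is an arbitrary constant field in $\RR^3$ parallel to the plane $z=0$.

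\begin{assumption}\label{ass:V}
For some $\ell,\sigma>0$, the potential $V$ is bounded and holomorphic in the tube $\TT=\{|\Im x|<\sigma,\ |\Im z|<\ell+\sigma\}$, and the following hold.
\begin{enumerate}
\item[(v1)] On $\RR^\nu$, $V$ is real, non-negative and invariant under $(x,z)\mapsto(-x,-z)$, and $\liminf_\infty V>0$. It vanishes only at $\pm(a,0)$, where $a=|a|e_1\ne0$, and its Hessian there is positive definite.
\item[(v2)] $V$ is even in $z$, and there is a continuous function $c(x)>0$ such that
\begin{equation}\label{ridge}
\Re V(x,s+iy)-V(x,iy)\ge c(x)\min(s^2,1)\qquad(x\in\RR^n,\ s\in\RR,\ |y|\le\ell).
\end{equation}
\end{enumerate}
\end{assumption}

For $y=0$, \eqref{ridge} says that the wells are joined by a valley along $z=0$. We ask that the valley persist at imaginary $z$. By (v2), $V(x,iy)$ is real, even in $y$, and strictly concave in $y$.

The metric lives on the space of points $X=(x,\eta)$, where $\eta$ is the momentum dual to $z$. For a covector $\Xi=(p,y)$ set
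\begin{align}
\cH(X,\Xi)&=|p|^2-(\eta-b\cdot x)^2-V(x,-iy),\label{Ham}\\
F_\ell(X,\dot X)&=\max\big\{\Xi\cdot\dot X:\ \cH(X,\Xi)\le0,\ |y|\le\ell\big\}.\label{metric}
\end{align}
We call the Finsler metric $F_\ell$ the \emph{magnetic Agmon metric}. It degenerates only at the wells $X_\pm=\pm(a,b\cdot a)$. Let $S_\ell$ be the distance from $X_-$ to $X_+$. Our last hypothesis says that the tube is wide enough for the given field.

\begin{assumption}\label{ass:width}
$S_{\ell'}=S_\ell$ for some $0<\ell'<\ell$. We write $S=S_\ell$.
\end{assumption}

If $(X,\Xi)$ solves Hamilton's equations for $\cH$, then $\gamma=(x,-iy)$ solves the Euler--Lagrange equations of \eqref{action}. An \emph{instanton} is a solution, possibly complex, which runs from the rest point at the left well to the rest point at the right well. Its action is \eqref{action}, integrated over $\RR$. We call it \emph{minimal} if $(X,\Xi)$ is real, $|y|<\ell$, and the action equals $S$. Along a minimal instanton $x$ is real and $z$ is imaginary.

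Let $E_e$ and $E_o$ be the lowest eigenvalues of $H^\lambda$ on functions which are even, respectively odd, under inversion. For large $\lambda$ they are the two lowest eigenvalues.

\begin{thm}[The tunneling exponent]\label{thm:exp}
Let $b\in\RR^n$ be arbitrary, and suppose Assumptions \ref{ass:V} and \ref{ass:width} hold. Then a minimal instanton exists. For all large $\lambda$ we have $E_o>E_e$, and
\begin{equation}\label{main1}
\lim_{\lambda\to\infty}-\frac1\lambda\log(E_o-E_e)=S .
\end{equation}
\end{thm}

No exceptional set of couplings is removed, and the instantons need not be isolated. Under the usual non-degeneracy conditions we can say more, and we can leave the class (v2).

\begin{assumption}\label{ass:nd}
Up to time translation there are finitely many minimal instantons. Each meets the hyperplane $\{x_1=0\}$ exactly once, transversally. Along each, every solution of the linearized equations which decays at both ends is a multiple of $(\dot X,\dot\Xi)$.
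\end{assumption}

Call $W$ \emph{admissible} if it is bounded and holomorphic in $\TT$, real on $\RR^\nu$, invariant under inversion, and normalized by $\inf_{\RR^\nu}W=0$. An admissible potential need not be even in $z$ or satisfy \eqref{ridge}.

\begin{thm}[The tunneling formula and its stability]\label{thm:formula}
Suppose that $V$ satisfies Assumptions \ref{ass:V}, \ref{ass:width} and \ref{ass:nd}. There is $\eps>0$ such that the following holds for the operator \eqref{H} with any admissible potential $W$ satisfying $\sup_\TT|W-V|<\eps$. The minimal instantons of $V$ continue to complex instantons of $W$, with actions $S_k(W)$, and as $\lambda\to\infty$
\begin{equation}\label{main2}
E_o-E_e=\lambda^{3/2}\,\Re\sum_k\big(A_k(W)+o(1)\big)e^{-\lambda S_k(W)} .
\end{equation}
As $W\to V$ we have $S_k(W)\to S$ and $A_k(W)\to A_k(V)>0$. If $V$ has only one minimal instanton, then $S_1(W)$ is real, and for some $A(W)>0$
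\begin{equation}\label{main3}
E_o-E_e=\big(A(W)+o(1)\big)\lambda^{3/2}e^{-\lambda S_1(W)} .
\end{equation}
\end{thm}

The constants $A_k$ are given in \eqref{Ak}.

Helffer and Sj\"ostrand \cite{HS87} proved a formula of the type \eqref{main2} for analytic potentials when the field is sufficiently weak; see also \cite{Rou}. For fields which are not weak, the exponent was known in two situations. One is that of radial, compactly supported wells, where the bounds of \cite{FSW22} were sharpened in \cite{HK,Mor}. The other is that of potentials quadratic in $z$, which a Fourier transform in $z$ reduces to a non-magnetic problem \cite{BDN}. For smooth non-radial wells the splitting can vanish \cite{FSW25a}, even for a fixed potential and infinitely many $\lambda$ \cite{B+}, so \eqref{main1} needs some hypothesis. The lower bounds of \cite{FSW25b,FKSW} apply to non-radial wells, but require small $b$ and exclude a set of couplings or separations. To our knowledge, Theorem \ref{thm:formula} is the first tunneling formula for an open set of electric double wells at arbitrary field strength.

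\begin{rem}
For $b=0$, $S$ is the ordinary Agmon distance and \eqref{main1} is \eqref{simon}. If $b$ is replaced by $\tau b$, the substitution $\eta\mapsto\tau\eta$ in \eqref{metric} shows that $S_\ell$ is non-decreasing in $\tau>0$. So in this class the field can only suppress tunneling.
\end{rem}

\begin{rem}
We do not answer the Question for all analytic potentials. Far from the class (v2), we do not know which complex trajectory governs the splitting. Compactly supported wells are not analytic and are not covered.
\end{rem}

\subsection{Remarks on the probabilistic approach}

Complex tunneling trajectories have long been used in the physics literature \cite{JK,SDP}. The difficulty is to justify moving the contour of the path integral to such a trajectory. Condition \eqref{ridge} does this over a short time step: after the shift $z\mapsto z-iy(s)$, the modulus of the integrand is largest at the saddle, and the remaining Gaussian integral is positive. So the heat kernel in the variables $(x,\eta)$ is positive, for large $\lambda$, wherever it matters for tunneling. Theorem \ref{thm:exp} then follows from a Perron--Frobenius argument in the spirit of \cite{Sim84}. In Theorem \ref{thm:formula} the kernel is no longer real, and we let it act on holomorphic functions instead.

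The partial Fourier transform is taken from \cite{BDN}. When $\mathrm{const}-V$ is a positive definite function of $z$, it makes the semigroup exactly positivity preserving; \eqref{ridge} does not imply this. Finsler metrics govern tunneling for difference operators in the work of Klein and Rosenberger \cite{KR}. Analyticity in one variable also leads to an Agmon distance in the purely magnetic problem \cite{FGMR}.

\subsection{Applications to specific double wells}

\begin{prop}\label{prop:ex}
\begin{enumerate}
\item Let $V(x,z)=V_\infty-\sum_jg_j(x)e^{-\tau_jz^2}$ be a finite sum, where $\tau_j>0$ and the $g_j$ are positive on $\RR^n$ and bounded and holomorphic for $|\Im x|<\sigma$. If $V$ satisfies (v1), then for every $b$ Assumptions \ref{ass:V} and \ref{ass:width} hold for all large $\ell$.
\item Let $n=1$, $b\ne0$, $\tau>0$ and $V(x,z)=V_1(x)+\tau(1-e^{-z^2})$, with $V_1$ bounded and holomorphic in a strip. If $V$ satisfies (v1), then Assumptions \ref{ass:V}, \ref{ass:width} and \ref{ass:nd} hold for all large $\ell$, and there is only one minimal instanton.
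\end{enumerate}
\end{prop}

Part 1 includes the sum of two Gaussian wells, isotropic or elongated along the coordinate axes, whenever it has two minima. For these \eqref{main1} holds at every field strength. For two isotropic Gaussian wells in $\RR^3$ it also holds for every direction of the field. By part 2, \emph{for every $b\ne0$ in the plane, \eqref{main3} holds on a non-empty open set of admissible potentials.}

\subsection{Outline of the paper}

Section \ref{sec:action} studies the classical action. Section \ref{sec:kernel} introduces the transfer operator, states the asymptotics of its kernel, and gives the strategy. Theorems \ref{thm:exp} and \ref{thm:formula} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. The stationary phase argument is in Section \ref{sec:fki}. The appendices contain a weighted resolvent estimate and the proof of Proposition \ref{prop:ex}.

\subsection{Notation and conventions}

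\begin{enumerate}
\item $d$ is the distance for $F=F_\ell$, and $d_\pm(X)=d(X_\pm,X)$. Thus $d_+(X)=d_-(-X)$.
\item $B_\pm(\rho)$ is the ball of radius $\rho$ about $X_\pm$, and $\tilde u(X)=u(-X)$.
\item $C_1=3+\sup\{\|\nabla_x^2V(x,iy)\|:x\in\RR^n,|y|\le\ell\}$. We fix a time step $t>0$ with $C_1t^2\le1$.
\item $W$ denotes an admissible potential close to $V$, and $W=V$ is allowed. Objects without a superscript $W$, such as $d$ and $S$, refer to $V$. Limits $\lambda\to\infty$ are taken with $W$ fixed.
\end{enumerate}

\section{The classical action}\label{sec:action}

\subsection{One time step}

The Legendre transform of $\cH$, restricted to $|y|\le\ell$, is
\[
L(X,\dot X)=\frac14|\dot x|^2+(\eta-b\cdot x)^2+\max_{|y|\le\ell}\big(y\dot\eta+V(x,-iy)\big).
\]
Let $\cA(X,X')$ be the infimum of $\int_0^tL\,ds$ over $H^1$ curves from $X$ to $X'$. It is symmetric and invariant under inversion, and $\cA(X_\pm,X_\pm)=0$.

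\begin{lem}\label{lem:basic}
The functions $d_\pm$ are locally Lipschitz, positive away from $X_\pm$, and at least $c|X|-C$. Moreover,
\begin{equation}\label{DP}
\cA\ge d,\qquad d_\pm(X')=\inf_X\big(d_\pm(X)+\cA(X,X')\big).
\end{equation}
For each $\rho>0$ there is $c_\rho>0$ such that
\begin{equation}\label{coercive}
\cA(X,X')\ge c_\rho(1+|X-X'|)\quad\text{unless }(X,X')\in B_-(\rho)^2\cup B_+(\rho)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $U(X)=V(x,0)+(\eta-b\cdot x)^2$. It is bounded below by a positive constant outside any neighborhood of $X_\pm$. Since $0\le V(x,0)-V(x,iy)\le Cy^2$,
\[
c\min(1,\sqrt U)\,|v|\le F(X,v)\le C(1+|X|)|v| .
\]
This gives the first sentence.

We have $\tau L(X,v/\tau)=\sup_{|y|\le\ell}(\Xi\cdot v-\tau\cH)$, and by convex duality the infimum over $\tau>0$ is $F(X,v)$. Hence $L\ge F$. Also, a polygon can be parametrized, piece by piece, so that $\int L$ is as close as we like to its length. Since waiting at $X_\pm$ costs nothing, \eqref{DP} follows.

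Finally, $L\ge U$ and $L\ge c|\dot X|-C$. A curve with a point outside $B_\pm(\rho)$ either stays outside $B_\pm(\rho/2)$ or crosses one of the two shells. In both cases $\int_0^tL$ is bounded below, and \eqref{coercive} follows.
\end{proof}

Let $X=(x,\eta)$ and $X'=(x',\eta')$. For an $H^1$ path $\Gamma=(\Gamma_x,\Gamma_z)$ in $\TT$ with $\Gamma_x(0)=x$ and $\Gamma_x(t)=x'$, define
\begin{equation}\label{Sdef}
\cS[\Gamma]=\int_0^t\Big(\frac14\dot\Gamma\cdot\dot\Gamma-i(b\cdot\Gamma_x)\dot\Gamma_z+W(\Gamma)\Big)ds+i\eta'\Gamma_z(t)-i\eta\Gamma_z(0).
\end{equation}
The endpoints of $\Gamma_z$ are free. For $W=V$, real $X,X'$, and real paths $\xi,y$,
\[
\cS[\xi,-iy]=\int_0^t\Big(\frac14|\dot\xi|^2-\frac14\dot y^2-(b\cdot\xi)\dot y+V(\xi,-iy)\Big)ds+\eta'y(t)-\eta y(0).
\]
This is strictly convex in $\xi$, because $C_1t^2\le1$. It is strictly concave in $y$ on $|y|\le\ell$, by (v2).

\begin{lem}\label{lem:minimax}
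For all real $X,X'$,
\begin{equation}\label{minimax}
\cA(X,X')=\max_{y\in H^1,\ |y|\le\ell}\ \min_\xi\ \cS[\xi,-iy].
\end{equation}
In particular, $\cA$ is lower semicontinuous.
\end{lem}

\begin{proof}
For a curve $(\xi,\eta(\cdot))$ from $X$ to $X'$ we have $\int L=\sup_yI$, where
\[
I=\int_0^t\Big(\frac14|\dot\xi|^2+(\eta(s)-b\cdot\xi)^2+y\dot\eta+V(\xi,-iy)\Big)ds
\]
and $y$ ranges over the weakly compact convex set $\{|y|\le\ell\}\subset L^2$. The functional $I$ is convex and continuous in the curve, and concave and weakly upper semicontinuous in $y$. By the minimax theorem \cite{Sion} we may exchange the infimum and the supremum.

If $y\notin H^1$, the infimum over $\eta(\cdot)$ is $-\infty$. If $y\in H^1$, integrating by parts and completing the square shows that it is $\cS[\xi,-iy]$. The extrema in \eqref{minimax} are attained by coercivity in $H^1$. Lastly, \eqref{minimax} is a supremum of continuous functions of $(X,X')$.
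\end{proof}

Call a real pair $(X,X')$ \emph{interior} if $\cS$, with $W=V$, has a critical path $(\xi,-iy)$ with $\xi,y$ real and $|y|<\ell$. This path is then the unique saddle point in \eqref{minimax}, and its action is $\cA(X,X')$.

The Hessian of $\cS$ there is positive definite in $\xi$ and negative definite in $y$, hence invertible. By the implicit function theorem the interior pairs form an open set. The critical path also continues to nearby complex $(X,X')$ and nearby $W$, holomorphically in $(X,X')$ and continuously in $W$. We denote its action by $\cA^W(X,X')$.

Put $p=\dot\Gamma_x/2$, $y=i\Gamma_z$ and $\eta(s)=b\cdot\Gamma_x+\dot y/2$. The Euler--Lagrange equations and the free boundary conditions say that we obtain a trajectory from $X$ to $X'$ of the Hamiltonian $\cH^W$, defined by \eqref{Ham} with $W$ in place of $V$. Furthermore,
\begin{equation}\label{gen}
\cA^W=\int_0^t(\Xi\cdot\dot X-\cH^W)\,ds,\qquad\nabla_X\cA^W=-\Xi(0),\qquad\nabla_{X'}\cA^W=\Xi(t).
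\end{equation}
The matrix $\nabla_{X'}\nabla_X\cA$ is invertible. Indeed, a null vector would give a non-zero solution of the linearized equations with zero data at time $t$.

\subsection{Minimal instantons}

Define
\[
\cM=\{(X,X'):\ d_-(X)+\cA(X,X')+d_+(X')=S\}.
\]
The function in braces is at least $S$, lower semicontinuous, and grows at least linearly. So $\cM$ is compact, and it contains $(X_-,X_-)$ and $(X_+,X_+)$.

\begin{prop}\label{prop:inst}
Every pair in $\cM$ is interior. Every point $X\ne X_\pm$ with $d_-(X)+d_+(X)=S$ lies on a minimal instanton, and such points exist. The curves from $X_-$ to $X_+$ with $\int_\RR L=S$ are exactly the projections of minimal instantons.
\end{prop}

\begin{proof}
Let $(X,X')\in\cM$, and mark with a prime the quantities defined with $\ell'$. Then
\[
S=S_{\ell'}\le d_-'(X)+\cA'(X,X')+d_+'(X')\le d_-(X)+\cA(X,X')+d_+(X')=S,
\]
so $\cA'=\cA$ at this pair. A maximizer $y$ in \eqref{minimax} for $\ell'$ is therefore a maximizer for $\ell$, at which the constraint is inactive. The inner minimizer $\xi$ is non-degenerate and depends smoothly on $y$, so $(\xi,-iy)$ is a critical path.

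The minimum of $d_+$ on $\{d_-=S/2\}$ is $S/2$. Hence there is a point $X_0\neq X_\pm$ with $d_-+d_+=S$. The infima in \eqref{DP} are attained, so any such point belongs to a sequence $(X_j)_{j\in\mathbb Z}$ with
\[
d_-(X_{j+1})=d_-(X_j)+\cA(X_j,X_{j+1}),\qquad (X_j,X_{j+1})\in\cM .
\]
The series $\sum\cA(X_j,X_{j+1})$ converges. By \eqref{coercive} and the monotonicity of $d_-(X_j)$, we get $X_j\to X_\pm$ as $j\to\pm\infty$, and the sum is $S$.

Each $X_j$ minimizes $\cA(X_{j-1},\cdot)+\cA(\cdot,X_{j+1})$. By \eqref{gen}, the momenta of consecutive trajectories agree at $X_j$. Together these trajectories form a minimal instanton.

Along a minimal instanton $\Xi\cdot\dot X-\cH=L$, so $\int L=S$. Conversely, sample a curve with $\int L=S$ at the times $jt$. Consecutive pairs lie in $\cM$, and each segment attains $\cA$. With $y$ fixed at the saddle point, $I$ is strictly convex in the curve and $I\le\int L$. So each segment is the projection of the trajectory, and the preceding argument applies.
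\end{proof}

\section{The transfer operator and outline of the proofs}\label{sec:kernel}

\subsection{The transfer operator}

We use two standard facts about \eqref{H} with potential $W$.

The first is the harmonic approximation \cite{Mat}. There are $e_0,c>0$ such that, for large $\lambda$, the spectrum below $\lambda(e_0+c)$ in each parity sector is one simple eigenvalue. These eigenvalues are $E_e,E_o=\lambda e_0+o(\lambda)$.

The second is the non-magnetic Agmon estimate, which remains valid in a magnetic field \cite{HS87}. The normalized eigenfunctions $\psi_e,\psi_o$ satisfy $\|1_{|z|>R}\psi\|\le e^{-\lambda(cR-C)}$ for large $\lambda$, with $c,C$ uniform for $W$ near $V$.

We shall cut off large $z$ with an entire function. For $\theta>0$ put
\[
m(z)=\Big(\frac{\lambda\theta}\pi\Big)^{1/2}\int_{-R}^Re^{-\lambda\theta(z-s)^2}ds .
\]
Then $0<m\le1$ on $\RR$, and for real $s,y$
\begin{equation}\label{mbounds}
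\begin{gathered}
|m(s+iy)|\le e^{\lambda\theta y^2}m(s),\qquad m(s)\le e^{-\lambda\theta(|s|-R)_+^2},\\
|1-m(s+iy)|\le e^{\lambda\theta(y^2-(R-|s|)^2)}\quad(|s|\le R).
\end{gathered}
\end{equation}
Let $M=4S+8$. Given $\theta$, fix $R\ge\ell+\sigma+3$ so large that $\|(1-m)\psi_{e,o}\|\le e^{-\lambda M}$ for large $\lambda$. Define
\[
K=m\,e^{-tH^\lambda/\lambda}\,m .
\]
The operator $K$ is non-negative and commutes with inversion. Its min-max values do not exceed those of $e^{-tH^\lambda/\lambda}$, and $\psi_e,\psi_o$ are quasimodes with error $O(e^{-\lambda M})$. So in each parity sector $K$ has one simple eigenvalue
\begin{equation}\label{mu}
\mu_{e,o}=e^{-tE_{e,o}/\lambda}+O(e^{-\lambda M})\ \longrightarrow\ \mu_0:=e^{-te_0},
\end{equation}
and the rest of its spectrum lies below a constant $\mu_1<\mu_0$. Its two eigenfunctions differ from $\psi_e,\psi_o$ by $O(e^{-\lambda M})$.

From now on we apply the unitary transform $(\lambda/2\pi)^{1/2}\int e^{-i\lambda z\eta}\,\cdot\,dz$, so that functions depend on $X=(x,\eta)$. Inversion acts as $u\mapsto\tilde u$. We write $K(X',X)$ for the kernel of $K$.

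\begin{thm}[Stationary phase for the heat kernel]\label{thm:kernel}
Let $\delta_1>0$, and let $\cC$ be a compact set of interior pairs. For each sufficiently small $\theta$ there is $\eps_0>0$ such that the following hold if $\sup_\TT|W-V|<\eps_0$ and $\lambda$ is large.
\begin{enumerate}
\item For all real $X$, the kernel is holomorphic in $|\Im X'|<\eps_0$, and
\begin{equation}\label{rough}
|K(X',X)|\le\exp\big(-\lambda(\cA(X,\Re X')-\delta_1)\big).
\end{equation}
\item In the complex $\eps_0$-neighborhood of $\cC$, the kernel is holomorphic and, uniformly,
\begin{equation}\label{sharp}
K(X',X)=\lambda^{\nu/2}e^{-\lambda\cA^W(X,X')}\big(\alpha^W(X,X')+o(1)\big).
\end{equation}
The amplitude $\alpha^W$ is holomorphic, and continuous in $W$.
\item If $W=V$, the kernel is real at real points, and $\alpha^V>0$ on $\cC$.
\end{enumerate}
\end{thm}

The proof is in Section \ref{sec:fki}. The bound \eqref{rough} suffices to construct a state localized in the left well.

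\begin{lem}\label{lem:loc}
Given small $\delta,\rho>0$, there is $\delta_1>0$ with the following property. Let $\cK$ be a self-adjoint operator which commutes with inversion and whose kernel satisfies \eqref{rough} at real points. Suppose that in each parity sector $\cK$ has one simple eigenvalue tending to $\mu_0$, with the rest of the spectrum below $\mu_1$.

Then, for large $\lambda$, there is a normalized $u$ such that $u+\tilde u$ and $u-\tilde u$ are the two eigenfunctions, $\|1_{B_-(\rho)}u\|\to1$, and
\begin{equation}\label{decay}
|u(X)|\le\exp\big(-\lambda((1-\delta)d_-(X)-5\delta)\big).
\end{equation}
If $\cK=K$, then $u$ is holomorphic in $|\Im X|<\eps_0$, and \eqref{decay} holds there with $d_-(\Re X)$.
\end{lem}

This is proved in Appendix \ref{app:loc}. For $\cK=K$ we thus have
\begin{equation}\label{Ku}
Ku=\mu u+\varrho\,\tilde u,\qquad\mu=\tfrac12(\mu_e+\mu_o),\quad\varrho=\tfrac12(\mu_e-\mu_o).
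\end{equation}
Pair \eqref{Ku} with $\tilde u$ and use \eqref{DP}, \eqref{rough} and \eqref{decay}. This gives, with $C$ independent of $\delta$,
\begin{equation}\label{upper}
|\ip{\tilde u}u|+|\varrho|\le e^{-\lambda(S-C\delta)} .
\end{equation}

\subsection{Strategy for the proofs}

For Theorem \ref{thm:exp}, the upper bound on the splitting is \eqref{upper}. The lower bound takes three steps.
\begin{enumerate}
\item[] Step 1: Restrict the kernel of $K$ to a neighborhood of $\cM$. The result $K_+$ has a non-negative kernel.
\item[] Step 2: Show that the splittings of $K$ and $K_+$ differ by much less than $e^{-\lambda S}$.
\item[] Step 3: Bound the splitting of $K_+$ from below, using positivity along one instanton.
\end{enumerate}
For Theorem \ref{thm:formula}, we insert \eqref{sharp} into \eqref{Ku}. This determines $u$ first in a complex neighborhood of the left well and then along each instanton. Green's formula on $\{x_1=0\}$ gives the splitting.

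\section{Proof of Theorem \ref{thm:exp}}\label{sec:proof1}

Here $W=V$. A minimal instanton exists by Proposition \ref{prop:inst}.

\subsection{Step 1: a positive kernel}

The set of interior pairs is open, and it is invariant under inversion and under $(X,X')\mapsto(X',X)$. Choose a compact neighborhood $\cN$ of $\cM$ which consists of interior pairs and has both symmetries. By compactness and \eqref{coercive}, there is $c_0>0$ such that outside $\cN$
\begin{equation}\label{gapN}
d_-(X)+\cA(X,X')+d_+(X')\ge S+2c_0,\qquad\cA(X,X')\ge2c_0(1+|X-X'|).
\end{equation}

Let $\delta>0$ be small compared with $c_0$. Choose $\rho>0$ so that $B_\pm(\rho)^2\subset\cN$ and $\cA\le\delta$ on these two sets. Take $\delta_1<c_0/2$ as in Lemma \ref{lem:loc}, and then $\theta$ as in Theorem \ref{thm:kernel} with $\cC=\cN$.

Let $K_+$ have the kernel $1_\cN K$, and put $Q=K-K_+$. By Theorem \ref{thm:kernel}, the kernel of $K_+$ is non-negative for large $\lambda$. By \eqref{rough}, \eqref{gapN} and Schur's test, $\|Q\|\le e^{-c_0\lambda}$. So Lemma \ref{lem:loc} applies to $K_+$. Denote its eigenvalues by $\mu^+_{e},\mu^+_o$ and its localized state by $u^+$. The spectral subspaces of $K$ and $K_+$ are $o(1)$-close, and $u,u^+$ both concentrate in $B_-(\rho)$. Hence $|\ip u{u^+}|\to1$.

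\subsection{Step 2: comparison of the splittings}

Evaluate $Q$ between the eigenfunctions $u\pm\tilde u$ of $K$ and $u^+\pm\tilde u^+$ of $K_+$. With the upper sign for $e$ and the lower sign for $o$,
\[
\mu_{e,o}-\mu^+_{e,o}=\frac{\ip u{Qu^+}\pm\ip{\tilde u}{Qu^+}}{\ip u{u^+}\pm\ip{\tilde u}{u^+}} .
\]
By \eqref{rough}, \eqref{decay} and \eqref{gapN},
\[
|\ip u{Qu^+}|\le e^{-c_0\lambda},\qquad|\ip{\tilde u}{u^+}|\le e^{-\lambda(S-C\delta)},\qquad|\ip{\tilde u}{Q u^+}|\le e^{-\lambda(S+2c_0-C\delta)} .
\]
The even and odd quotients therefore agree to high accuracy:
\begin{equation}\label{compare}
\big|(\mu_e-\mu_o)-(\mu_e^+-\mu_o^+)\big|\le e^{-\lambda(S+c_0/2)} .
\end{equation}

\subsection{Step 3: lower bound for the positive kernel}

Sample a minimal instanton at the times $jt$. Choose $k$ so that $X_{\pm k}$ lies in $B_\pm(\rho)$, and put $N=2k+2$. In the integral for the kernel of $K_+^N$, keep only intermediate points in tiny fixed balls about $X_{-k},\dots,X_k$. By \eqref{sharp},
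\begin{equation}\label{chain}
K_+^N(X',X)\ge e^{-\lambda(S+3\delta)}\qquad\big(X\in B_-(\rho),\ X'\in B_+(\rho)\big).
\end{equation}

Let $\chi$ be the real, normalized, odd eigenfunction of $K_+$, with positive and negative parts $\chi_\pm$. Half of its mass, up to $o(1)$, lies in $B_-(\rho)$. After a change of sign, $\int_{B_-(\rho)}\chi_+^2\ge1/5$. Since $|\chi|\le2e^{5\delta\lambda}$ by \eqref{decay}, and $\chi$ is odd,
\[
\int_{B_+(\rho)}\chi_-=\int_{B_-(\rho)}\chi_+\ge\tfrac1{10}e^{-5\delta\lambda} .
\]
The function $|\chi|$ is even, and $K_+\ge-o(1)$ as an operator. So the norm of $K_+$ on even functions is $\mu_e^+$, and
\[
(\mu_e^+)^N-(\mu_o^+)^N\ge\ip{|\chi|}{K_+^N|\chi|}-\ip\chi{K_+^N\chi}=4\ip{\chi_-}{K_+^N\chi_+}\ge c\,e^{-\lambda(S+13\delta)} .
\]
Here $N$ is fixed and both eigenvalues tend to $\mu_0$. Together with \eqref{compare} and \eqref{upper}, this yields
\[
e^{-\lambda(S+14\delta)}\le\mu_e-\mu_o\le2e^{-\lambda(S-C\delta)}
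\]
for large $\lambda$. By \eqref{mu}, the same bounds hold for $E_o-E_e$, up to factors of order $\lambda$. Since $\delta$ is arbitrarily small, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:formula}}\label{sec:proof2}

\subsection{The phase}

Near the rest point $(X_-,0)$, $\cH$ is a positive definite quadratic form in $\Xi$, minus a positive definite quadratic form in $X-X_-$, plus cubic terms. Such a point is hyperbolic. Its local unstable manifold is a graph $\Xi=\nabla\varphi(X)$, where $\varphi$ is analytic, $\varphi(X_-)=0$ and $\varphi''(X_-)>0$; see \cite[Chapter 3]{DS}.

Since $\cH(X,\nabla\varphi)=0$, we have $\nabla\varphi\cdot v\le F(X,v)$, with equality along the flow. Hence $\varphi=d_-$ near $X_-$. The flow for time $-t$ on the unstable manifold projects to a map $Y$. Its derivative at $X_-$ is a strict contraction in the Euclidean norm defined by $\varphi''(X_-)$, and we use this norm throughout the section.

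Parametrize each minimal instanton so that it meets $\{x_1=0\}$ at time $0$, and put $X_j=X(jt)$.

\begin{lem}\label{lem:geo}
For every $j$, the function $d_-$ is analytic near $X_j$, and the graph of $\nabla d_-$ there is a piece of the unstable manifold. The function $Z\mapsto d_-(Z)+\cA(Z,X_j)$ has the unique minimizer $X_{j-1}$, which is non-degenerate. The same holds with $X_j$ and $X_{j-1}$ both replaced by $X_-$.

On $\{x_1=0\}$, the function $d_-+d_+$ attains its minimum $S$ only at the points $X_0$ of the minimal instantons. These minima are non-degenerate.
\end{lem}

\begin{proof}
The assertions at $X_-$ follow from $\varphi''(X_-)>0$ and $\cA\ge0$.

If $Z$ is a minimizer for $X_j$, then $(Z,X_j)\in\cM$. As in Proposition \ref{prop:inst}, the trajectory from $Z$ arrives at $X_j$ with the momentum of the instanton. So $Z=X_{j-1}$.

Suppose $d_-$ is analytic near $X_{j-1}$, as it is for very negative $j$. The function
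\[
(Z,Z')\mapsto d_-(Z)+\cA(Z,Z')+\cA(Z',X_{j+1})
\]
has a minimum at $(X_{j-1},X_j)$, so its Hessian is non-negative. If $v$ is a null vector of the $ZZ$ block, then $(v,0)$ is a null vector of the whole Hessian. Then $\nabla_{Z'}\nabla_Z\cA\,v=0$, so $v=0$. This proves non-degeneracy. By \eqref{DP}, \eqref{gen} and the implicit function theorem, the assertions on $d_-$ pass to $X_j$.

By symmetry, $d_+$ is analytic near $X_0$, and the graph of $-\nabla d_+$ lies in the stable manifold of $(X_+,0)$. The location of the minima on $\{x_1=0\}$ follows from Proposition \ref{prop:inst}. A null vector $v$ of the non-negative Hessian of $d_-+d_+$ gives a vector $(v,d_-''v)$ tangent to both manifolds. It generates a linearized solution which decays at both ends. By Assumption \ref{ass:nd}, $v$ is a multiple of $\dot X(0)$, which is transversal to the hyperplane.
\end{proof}

Now let $W$ be close to $V$. It has two non-degenerate zeros. The left one, $(x_*,z_*)$, gives a rest point of $\cH^W$ at zero energy, with
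\[
X_*=(x_*,b\cdot x_*)\ \text{ real},\qquad\Xi_*=(0,iz_*)\ \text{ imaginary}.
\]
By the holomorphic unstable manifold theorem, its unstable manifold is the graph of $\nabla\varphi^W$ over a fixed complex neighborhood of $X_-$, where $\varphi^W(X_*)=0$. Since $\Xi_*$ is imaginary, $\Re\varphi^W$ has a non-degenerate minimum at $X_*$ on the real space.

Fix $j_0<0$ so that $X_{j_0}$ is close to $X_-$. Using Lemma \ref{lem:geo}, continue $\varphi^W$ to neighborhoods of $X_{j_0+1},\dots,X_0$ by
\begin{equation}\label{phi}
\varphi^W(X)=\varphi^W(Y^W(X))+\cA^W(Y^W(X),X),
\end{equation}
where $Y^W(X)$ is the critical point of $Z\mapsto\varphi^W(Z)+\cA^W(Z,X)$. By \eqref{gen}, the identity \eqref{phi} also holds near $X_-$, where $Y^W$ is the backward flow. As $W\to V$, the functions $\varphi^W$ and $Y^W$ converge to the holomorphic extensions of $d_-$ and of the minimizer $Y$.

\subsection{One step along the instanton}

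We use boxes of the form $\{|\Re X-\text{center}|<r,\ |\Im X|<r'\}$. There is one box $D_*$ centered at $X_-$, and for each minimal instanton there are boxes $D_j$ centered at $X_j$, $j_0\le j\le0$, with $D_{j_0}\subset D_*$. A \emph{step} is a pair $(D,D')$ equal to $(D_*,D_*)$ or to $(D_{j-1},D_j)$ with $j_0<j\le0$. The constants are chosen in the following order.

\begin{enumerate}
\item Choose the real radius of $D_*$, then $j_0$, then the other real radii in order of increasing $j$. We arrange the following for each step. The real pairs in $\overline D\times\overline{D'}$ are interior. For real $X\in\overline{D'}$, the function $Z\mapsto d_-(Z)+\cA(Z,X)$ has positive definite Hessian on the real part of $\overline D$, and its unique global minimizer $Y(X)$ lies in $D$. Also $d_-<S$ on the real part of $\overline{D'}$. For $D_*$ we use the contraction property of $Y$.
\item Choose $\delta$ and $\rho$ small compared with these radii and with the gaps $c$ in \eqref{gap1} and \eqref{gap2} below. Then choose $\delta_1$ by Lemma \ref{lem:loc}. Finally choose $\theta$ and $\eps_0$ by Theorem \ref{thm:kernel}, with $\cC$ the set of all the real pairs above.
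\item Choose the imaginary radii, small compared with $\eps_0$ and $\delta$, so that $Y(\overline{D'})\subset D$ for each step.
\item Choose $\eps$ much smaller still, so that $Y^W(\overline{D'})\subset D$ as well.
\end{enumerate}

Let $u$ be the localized state of $K$. On each box put $f=e^{\lambda\varphi^W}u$, and set
\[
w(X)=\frac{(2\pi)^{\nu/2}\,\alpha^W(Z,X)}{\det\big(\nabla_Z^2(\varphi^W(Z)+\cA^W(Z,X))\big)^{1/2}}\bigg|_{Z=Y^W(X)} .
\]
This function is holomorphic and non-zero. It is positive at real points when $W=V$.

\begin{lem}\label{lem:step}
For each step, uniformly for $X\in D'$,
\begin{equation}\label{step}
f(X)=\mu_0^{-1}w(X)\,f(Y^W(X))+o(1)\Big(1+\sup_D|f|\Big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{Ku}, $\mu u(X)=\int K(X,Z)u(Z)\,dZ-\varrho\,\tilde u(X)$. Let $B$ be the real part of $D$. For real $X\in\overline{D'}$ there is a uniform gap:
\begin{equation}\label{gap1}
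S-d_-(X)\ge c,\qquad d_-(Z)+\cA(Z,X)-d_-(X)\ge c(1+|Z|)\quad(Z\notin B).
\end{equation}
On $D'$, the function $\varphi^W(X)$ differs from $d_-(\Re X)$ by much less than $c$. So by \eqref{rough}, \eqref{decay} and \eqref{upper}, the term $\varrho\tilde u$ and the integral over $Z\notin B$ contribute exponentially small amounts to $f(X)$.

The integral over $B$ contributes
\begin{equation}\label{lap}
\mu^{-1}\int_Be^{\lambda\varphi^W(X)}K(X,Z)e^{-\lambda\varphi^W(Z)}f(Z)\,dZ .
\end{equation}
The integrand is holomorphic in $Z\in D$. By \eqref{sharp} it equals $\lambda^{\nu/2}(\alpha^W+o(1))e^{-\lambda\Phi}f$, where
\[
\Phi(Z)=\varphi^W(Z)+\cA^W(Z,X)-\varphi^W(X).
\]
Let $\zeta\in C_c^\infty(B;[0,1])$ equal $1$ near the image under $Y$ of the real part of $\overline{D'}$; it depends only on the real radii. Deform $B$, with its boundary fixed, by
\[
Z\mapsto Z+\zeta(Z)\big(Y^W(X)-Y(\Re X)\big).
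\]
The deformation stays in $D$. Near the critical point $Y^W(X)$ the new contour is a translate of the real space, and $\Re\Phi\ge c|Z-Y^W(X)|^2$ by \eqref{phi} and the positivity of the Hessian. On the rest of the contour $\Phi$ is close to its value for $W=V$ and real arguments, so $\Re\Phi\ge c$.

Laplace's method now gives \eqref{step}. Near the critical point, $\nabla f$ is bounded by $C\sup_D|f|$ by Cauchy's estimate.
\end{proof}

\subsection{The state near the well}

\begin{prop}\label{prop:wkb}
After multiplying $u$ by a constant of modulus one, $\lambda^{-\nu/4}f$ converges uniformly on each box to a holomorphic function $G$ without zeros. The function $G$ is continuous in $W$, and positive at real points when $W=V$.
\end{prop}

\begin{proof}
Let $B$ be the real part of $D_*$. The evaluation of \eqref{lap} with $f$ replaced by $1$ shows that $u_0=1_Be^{-\lambda\varphi^W}$ satisfies $Ku_0=(w+o(1))u_0$ on $B$. Since $|u_0|^2$ concentrates at $X_*$ and $\|K\|\to\mu_0$, we get
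\begin{equation}\label{wle}
|w(X_*)|\le\mu_0 .
\end{equation}

Let $N_\lambda=\sup_{D_*}|f|$. Since $\int_B|u|^2\to1$, we have $N_\lambda\ge c\lambda^{\nu/4}$. By Montel's theorem, any sequence $\lambda\to\infty$ has a subsequence along which $f/N_\lambda$ converges locally uniformly to some $g$. The map $Y^W$ sends $D_*$ into a compact subset of $D_*$. So \eqref{step} shows that the convergence is uniform, that $\sup|g|=1$, and that
\[
\mu_0\,g=w\cdot(g\circ Y^W).
\]

Let $k$ be the order of vanishing of $g$ at the fixed point $X_*$, and let $q<1$ be the norm of $dY^W(X_*)$. Comparing Taylor terms of degree $k$ gives $\mu_0\le|w(X_*)|q^k$. By \eqref{wle}, $k=0$. Hence $w(X_*)=\mu_0$, and iteration gives
\[
g=g(X_*)G_0,\qquad G_0(X)=\prod_{i\ge0}\frac{w((Y^W)^iX)}{w(X_*)} .
\]
The product converges and has no zeros.

Thus $f/f(X_*)\to G_0$ along every subsequence, and so as $\lambda\to\infty$. Choose the phase of $u$ so that $f(X_*)>0$. The condition $\int_B|u|^2\to1$ gives
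\[
\lambda^{-\nu/4}f(X_*)\to\pi^{-\nu/4}\det\big(\Re(\varphi^W)''(X_*)\big)^{1/4}.
\]
This proves the claim on $D_*$. Finitely many applications of \eqref{step} carry it to $D_0$, with $G=w(X_*)^{-1}w\cdot(G\circ Y^W)$ at each step.
\end{proof}

\subsection{The splitting}

Let $u^H$ be the projection of $u$ onto the span of $\psi_e,\psi_o$. Apply Green's formula on $\{x_1<0\}$ to the eigenfunctions $u^H\pm\tilde u^H$ of $H^\lambda$, and take real parts. This gives
\[
(E_o-E_e)\int_{x_1<0}\big(|u^H|^2-|\tilde u^H|^2\big)=2\Re\int_{x_1=0}\Big(u^H\,\partial_1\overline{\tilde u^H}-\overline{\tilde u^H}\,\partial_1u^H\Big).
\]
The integral on the left tends to $1$.

We may replace $u^H$ by $u$ on the right. Indeed, $\|u^H-u\|=O(e^{-\lambda M})$. Also $\|\partial_1^2u^H\|+\|\partial_1^2u\|\le C\lambda^2$, because $m$ commutes with $\partial_1$ and $\|\partial_1^2g\|\le C(\|H^\lambda g\|+\lambda^2\|g\|)$. The $L^2$ norms of $g$ and $\partial_1g$ on the hyperplane are at most $C\|g\|^{1/4}(\|g\|+\|\partial_1^2g\|)^{3/4}$. Since $M/4=S+2$, we obtain
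\begin{equation}\label{green}
(E_o-E_e)(1+o(1))=2\Re\int_{x_1=0}\big(u\,\partial_1u^\sharp-u^\sharp\,\partial_1u\big)+O(e^{-\lambda(S+1)}).
\end{equation}
Here $g^\sharp(X)=\overline{g(-\overline X)}$, which is holomorphic if $g$ is.

The set of crossing points $X_0$ is symmetric under inversion. So near each of them Proposition \ref{prop:wkb} describes both $u$ and $u^\sharp$, and the phase in \eqref{green} is
\[
\Psi=\varphi^W+(\varphi^W)^\sharp .
\]
For $W=V$ this is $d_-+d_+$. On the hyperplane, outside small fixed balls about the crossing points, Lemma \ref{lem:geo} gives
\begin{equation}\label{gap2}
d_-(X)+d_+(X)\ge S+c(1+|X|).
\end{equation}
By \eqref{decay} and Cauchy's estimate, that region contributes $O(e^{-\lambda(S+c/2)})$.

In the $k$th ball, the restriction of $\Psi$ to the complexified hyperplane has one non-degenerate critical point, close to the crossing point. Let $S_k(W)$ be the critical value. We deform the contour as in Lemma \ref{lem:step}, and Laplace's method gives \eqref{main2} with
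\begin{equation}\label{Ak}
A_k(W)=2(2\pi)^{n/2}\ \frac{\big(\partial_1\varphi^W-\partial_1(\varphi^W)^\sharp\big)\,G\,G^\sharp}{\det\big(\nabla^2\Psi|_{x_1=0}\big)^{1/2}},
\end{equation}
evaluated at the critical point. For $W=V$ the first factor in the numerator is $2p_1=\dot x_1(0)>0$. Hence $A_k(V)>0$.

It remains to identify $S_k(W)$. Reality and inversion symmetry of $W$ give $\overline{\cH^W(-\overline X,\overline\Xi)}=\cH^W(X,\Xi)$. The map $(X,\Xi)\mapsto(-\overline X,\overline\Xi)$ thus reverses the flow, and the graph of $-\nabla(\varphi^W)^\sharp$ lies in the stable manifold of the right rest point.

At the critical point, $\nabla\varphi^W$ and $-\nabla(\varphi^W)^\sharp$ have the same tangential components. Both solve $\cH^W=0$, with $p_1$ close to $\dot x_1(0)/2\ne0$. So they coincide, and the trajectory through this point is an instanton of $W$. By \eqref{gen} and \eqref{phi}, $S_k(W)=\int_\RR\Xi\cdot\dot X\,ds$. This is \eqref{action} plus the boundary terms of \eqref{Sdef}. The latter cancel, because $\eta z$ takes the same value at the two rest points.

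If there is only one minimal instanton, it crosses the hyperplane at the origin, and $\Psi^\sharp=\Psi$ there. The unique critical point is then fixed by $X\mapsto-\overline X$, so $S_1(W)$ is real. This gives \eqref{main3} with $A(W)=\Re A_1(W)$, which is positive for small $\eps$. \qed

\section{Stationary phase for the Feynman--Kac--It\^o formula}\label{sec:fki}

We now prove Theorem \ref{thm:kernel}.

\subsection{Moving the contour}

Let $\beta=(\beta_x,\beta_z)$, where $\beta_x$ is a Brownian bridge in $\RR^n$ from $0$ to $0$ on $[0,t]$, and $\beta_z$ is an independent Brownian motion started at $z$. Both have variance $2/\lambda$ per unit time. For a path $\Gamma$ as in \eqref{Sdef}, put
\begin{align*}
r(s,\beta)&=W(\Gamma(s)+\beta)-W(\Gamma(s))-\nabla W(\Gamma(s))\cdot\beta,\\
\mathcal R[\beta]&=-i\int_0^tb\cdot\beta_x\,d\beta_z+\int_0^tr(s,\beta(s))\,ds .
\end{align*}
Let $\cS'[\Gamma]\beta$ be the first variation of \eqref{Sdef}, understood as a Wiener integral. We claim that
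\begin{equation}\label{FKI}
\begin{split}
K(X',X)=\frac\lambda{2\pi}\Big(\frac\lambda{4\pi t}\Big)^{n/2}\int_\RR dz\ \mathbb E\Big[\,&m\big(\Gamma_z(0)+\beta_z(0)\big)\,m\big(\Gamma_z(t)+\beta_z(t)\big)\\
&\times e^{-\lambda(\cS[\Gamma]+\cS'[\Gamma]\beta+\mathcal R[\beta])}\Big]
\end{split}
\end{equation}
for every such $\Gamma$.

When $\Gamma_x$ is the straight line and $\Gamma_z=0$, this is the Feynman--Kac--It\^o formula \cite[Section 15]{SimFI}, Fourier transformed at both ends. By the Cameron--Martin theorem and the translation invariance of $dz$, the right side is the same for all real $\Gamma$.

For complex $\Gamma$, consider the paths $\Re\Gamma+\tau\Im\Gamma$. The right side is holomorphic in $\tau$ in a strip containing $0$ and $i$, since $W$ is bounded and $m$ has Gaussian decay. It is constant for real $\tau$, and hence constant. The same formula continues $K$ holomorphically to complex $X$ and $X'$.

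Since $C_1t^2\le1<\pi^2/4$, we have, uniformly in $\lambda$,
\begin{equation}\label{bridge}
\mathbb E\exp\Big(\lambda C_1\int_0^t|\beta_x|^2ds\Big)\le C .
\end{equation}

\subsection{The upper bound}

First let $W=V$ and let $X,X'$ be real. Take $\Gamma=(\xi,-iy)$, where $y$ and $\xi$ attain the extrema in \eqref{minimax}. Then $\cS[\Gamma]=\cA(X,X')$.

The first variation in the $x$ directions vanishes, since $\xi$ is a minimizer. In the $z$ direction it is purely imaginary, since $\partial_zV(x,-iy)$ is. By \eqref{ridge} and Taylor's formula in $x$,
\begin{equation}\label{Rer}
\Re r(s,\beta)\ge c\big(\xi(s)+\beta_x\big)\min(\beta_z^2,1)-(C_1-3)|\beta_x|^2 .
\end{equation}
So \eqref{mbounds} and \eqref{bridge} bound $|K|$ by $C\lambda^{1+n/2}\exp(-\lambda(\cA-2\theta\ell^2))$.

In general, use the path for $V$ and $(X,\Re X')$, and add $i\omega(s)$ to $\Gamma_x$, where $\omega(s)=(s/t)\Im x'$. The exponent $\cS+\cS'\beta+\mathcal R$ contains the potential only through $\int W(\Gamma+\beta)$. Its real part therefore changes by
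\[
O(\eps_0)+\int_0^tb\cdot\omega\,d\beta_z-\beta_z(t)\Im\eta' ,
\]
uniformly in $X$ and $\Re X'$. The last two terms involve only $\beta_z$. Taking the expectation and integrating against $m(z)\,dz$ costs a factor at most $C\exp(C\lambda(\eps_0R+\eps_0^2/\theta+\eps_0^2))$. Choosing first $\theta$ and then $\eps_0$ small gives \eqref{rough}.

\subsection{Asymptotics and positivity}

Near $\cC$, take $\Gamma$ to be the critical path. Then $\cS[\Gamma]=\cA^W$ and $\cS'[\Gamma]=0$.

For $W=V$ and pairs in $\cC$, the paths $\xi$ are uniformly bounded. Treating $|\beta_x|\le1$ and $|\beta_x|>1$ separately, \eqref{Rer} gives
\[
\Re r\ge c\min(\beta_z^2,1)-(C_1-2)|\beta_x|^2
\]
with a constant $0<c\le1$. Passing to nearby $W$ and nearby complex pairs changes $r$ by at most $\eps'\min(|\beta|^2,|\beta|)$, where $\eps'\to0$ as $\eps_0\to0$. So for small $\eps_0$
\begin{equation}\label{Rer2}
\Re r\ge c\min(\beta_z^2,1)-2\eps'\min(\beta_z^2,|\beta_z|)-C_1|\beta_x|^2 .
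\end{equation}
The last term is controlled by \eqref{bridge}, and $\beta_x$ is independent of $\beta_z$.

Consider the paths with $\sup|\beta_z|>1$. Either $|\beta_z|\ge1/2$ at all times, and the first term of \eqref{Rer2} gives a factor $e^{-\lambda ct/4}$. Or the oscillation of $\beta_z$ is at least $1/2$, which has probability $O(e^{-c'\lambda})$. By \eqref{mbounds} and the Cauchy--Schwarz inequality, these paths contribute to the integral in \eqref{FKI} at most
\[
C\,|e^{-\lambda\cA^W}|\exp\Big(-\lambda\big(c''-C\theta-C\eps'R-C\eps'^2/\theta\big)\Big).
\]
Here $c''>0$ does not depend on $\theta$. The last factor is exponentially small if first $\theta$, and then $\eps_0$, is chosen small.

On the paths with $\sup|\beta_z|\le1$, both factors $m$ are $1+o(1)$, by \eqref{mbounds} and the choice of $R$. Rescale $\beta=\lambda^{-1/2}\hat\beta$ and $z=\lambda^{-1/2}\hat z$. By \eqref{Rer2}, $|e^{-\lambda\mathcal R}|$ is at most
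\[
\exp\Big(C_1\int_0^t|\hat\beta_x|^2ds-\frac c2\int_0^t\hat\beta_z^2ds\Big),
\]
which is integrable with respect to $d\hat z$ and $\mathbb E$. Also $|\lambda r-\frac12\nabla^2W(\Gamma)\hat\beta\cdot\hat\beta|\le C\lambda^{-1/2}|\hat\beta|^3$. Dominated convergence gives \eqref{sharp}, uniformly, with
\[
\alpha^W=\frac1{2\pi(4\pi t)^{n/2}}\int_\RR d\hat z\ \mathbb E\exp\Big(i\int_0^tb\cdot\hat\beta_x\,d\hat\beta_z-\frac12\int_0^t\nabla^2W(\Gamma)\hat\beta\cdot\hat\beta\,ds\Big).
\]
This is holomorphic in $(X,X')$ and continuous in $W$.

Finally let $W=V$ and let the pair be real. Since $V$ and $m$ are even in $z$, reflecting $z$ in the original path integral shows that $K(X',X)$ is real.

Along $\Gamma=(\xi,-iy)$, the block $\nabla_x^2V$ is real, the block $\nabla_x\partial_zV$ is imaginary, and $\partial_z^2V>0$. Fix $\hat\beta_x$. The weight $\exp(-\frac12\int\partial_z^2V\,\hat\beta_z^2)$ turns $d\hat z\,\mathbb E$ into a finite centered Gaussian measure for $\hat\beta_z$. The remaining dependence on $\hat\beta_z$ is the exponential of $i$ times a real linear functional. The Fourier transform of a centered Gaussian measure is positive. Hence the integral over $\hat\beta_z$ is positive for each $\hat\beta_x$, and $\alpha^V>0$. \qed

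\appendix

\section{Proof of Lemma \ref{lem:loc}}\label{app:loc}

Decrease $\rho$ so that $d_\pm\le\delta$ on $B_\pm(\rho)$, and write $1_\pm$ for the indicators of these balls. Choose a $1$-Lipschitz function $\Theta$ which vanishes on $[0,\delta]$, is constant on $[S-\delta,S+\delta]$, and satisfies $\Theta(\tau)\ge\tau-3\delta$. Put $\phi=(1-\delta)\Theta(d_-)$. Then $\phi$ is constant on each ball, and by \eqref{DP}
\[
|\phi(X)-\phi(X')|\le(1-\delta)\cA(X,X').
\]
Take $\delta_1<\min(\delta,\delta c_\rho/2)$. The kernel of $e^{\lambda\phi}\cK e^{-\lambda\phi}-\cK$ vanishes on $B_-(\rho)^2\cup B_+(\rho)^2$, and elsewhere it is at most $2e^{-\lambda(\delta\cA-\delta_1)}$. By \eqref{coercive} and Schur's test,
\begin{equation}\label{conj}
\|e^{\lambda\phi}\cK e^{-\lambda\phi}-\cK\|+\|\cK-1_-\cK1_--1_+\cK1_+\|\le e^{-c\lambda}.
\end{equation}
The same bound holds, uniformly in $T$, with $\min(\phi,T)$ in place of $\phi$.

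Let $\psi$ be the normalized even eigenfunction, and let $\Pi$ be the spectral projection for the two eigenvalues. By \eqref{conj}, $g=1_-\psi$ is a quasimode with error $O(e^{-c\lambda})$, and $\|g\|^2\to1/2$. Thus $\Pi g=g+o(1)$. Put $u=\Pi g/\|\Pi g\|$. Then $u\pm\tilde u$ are non-zero, lie in the range of $\Pi$, and have definite parity. So they are the two eigenfunctions.

Write $\Pi g=\cK g_1$, where
\[
g_1=\frac1{2\pi i}\oint\zeta^{-1}(\zeta-\cK)^{-1}g\,d\zeta
\]
and the contour is a small fixed circle about $\mu_0$. By \eqref{conj} and a Neumann series, the resolvent conjugated by $e^{\lambda\min(\phi,T)}$ is bounded on the circle. Since $\phi=0$ on the support of $g$, letting $T\to\infty$ gives $\|e^{\lambda\phi}g_1\|\le C$. The Cauchy--Schwarz inequality and \eqref{rough} now yield
\[
|u(X')|\le Ce^{-\lambda(\phi(X')-\delta_1)}\,\big\|e^{-\lambda\delta\cA(\cdot,X')}\big\|_{L^2}.
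\]
The last norm is bounded, by \eqref{coercive}, and \eqref{decay} follows. For $\cK=K$ the same computation applies at complex $X'$. \qed

\section{Proof of Proposition \ref{prop:ex}}

For $\tau>0$ and real $s,y$,
\[
e^{\tau y^2}-\Re e^{-\tau(s+iy)^2}=e^{\tau y^2}\big(1-e^{-\tau s^2}\cos2\tau sy\big)\ge1-e^{-\tau s^2}.
\]
So in both parts, Assumption \ref{ass:V} holds for every $\ell$.

Moreover $V(x,iy)\to-\infty$ as $|y|\to\infty$, locally uniformly in $x$. Hence on any compact set, $F_\ell$ is independent of $\ell$ once $\ell$ is large. In particular $\sup_\ell S_\ell<\infty$. Since $F_\ell\ge F_1$ for $\ell\ge1$, all curves from $X_-$ to $X_+$ with $F_\ell$-length at most $S_\ell+1$ stay in one compact set. Therefore $S_\ell$ is eventually constant. This proves part 1, and Assumption \ref{ass:width} in part 2.

In part 2 we may take $b>0$, by reflecting $z$. The Lagrangian is
\[
L=\tfrac14\dot x^2+V_1(x)+(\eta-bx)^2+\Lambda(\dot\eta),
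\]
where $\Lambda$ is convex, and smooth on the values of $\dot\eta$ taken by minimal instantons. The only coupling between $x$ and $\eta$ is the term $-2bx\eta$.

\emph{Uniqueness.} Let $X^1,X^2$ be minimal instantons, translated so that $x^1(0)=x^2(0)=0$. Replacing them by their componentwise maximum $(x,\eta)$ and their componentwise minimum does not increase the sum of the two actions. So by Proposition \ref{prop:inst}, $(x,\eta)$ is again a minimal instanton. The differences $v=x-x^1\ge0$ and $\omega=\eta-\eta^1\ge0$ satisfy
\begin{equation}\label{coop}
\tfrac12\ddot v=q(s)v-2b\omega
\end{equation}
with $q$ bounded, and $v(0)=0$. The strong maximum principle gives $v\equiv0$, and then $\omega\equiv0$. The same argument applies to $X^2$, so $X^1=X^2$. Applied to two translates of one instanton, this also shows that $x$ vanishes only once.

\emph{Non-degeneracy.} The second variation
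\[
\mathcal Q(v,\omega)=\int_\RR\Big(\tfrac14\dot v^2+\tfrac12V_1''(x)v^2+(\omega-bv)^2+\tfrac12\Lambda''(\dot\eta)\dot\omega^2\Big)ds
\]
is non-negative on $H^1$. A real linearized solution $(v,\omega)$ which decays at both ends decays exponentially, by hyperbolicity, and so $\mathcal Q(v,\omega)=0$. Since $\mathcal Q(|v|,|\omega|)\le\mathcal Q(v,\omega)$, the pair $(|v|,|\omega|)$ minimizes $\mathcal Q$. It therefore solves an equation of the form \eqref{coop}.

By the strong maximum principle, either $v$ has no zero or $v\equiv\omega\equiv0$. So a decaying solution is determined by $v(0)$. The space of such solutions is thus spanned by the time derivative of the instanton, and $\dot x(0)\ne0$. This is Assumption \ref{ass:nd}. \qed

\end{document}
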